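\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\beeta}{\boldsymbol{\eta}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\hol}{\mathrm{hol}}
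\newcommand{\Sei}{\mathrm{Sei}}

\title{\textbf{Twistor propagators and Chern--Simons perturbation theory on Seifert manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the perturbative Chern--Simons invariants of Axelrod and Singer, in all loop orders, for every acyclic flat connection with compact simple structure group on a Seifert manifold with oriented base. The two-loop invariant is given by Dedekind sums, and all higher invariants vanish. For Brieskorn homology spheres, this proves that the Feynman integrals give the entire asymptotic series which each non-trivial flat $SU(2)$-connection contributes to the Witten--Reshetikhin--Turaev invariant. The proof moves the propagator along a twistor line to a point where every graph vanishes by its Hodge type.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

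\section{Introduction}
The Witten--Reshetikhin--Turaev invariant $W_k(M)$ of a closed oriented 3-manifold $M$ depends on a compact simple group $G$ and a level $k$. Witten's path integral predicts its behaviour for large $k$ (\cite{Wi}). Put $K=k+h^\vee$ and $\hbar=2\pi i/K$, where $h^\vee$ is the dual Coxeter number. A flat connection $\rho$ is called \emph{acyclic} if the cohomology of $M$ with coefficients in its adjoint local system vanishes. Such a connection should contribute to $W_k(M)$ the term
\begin{equation}\label{eq:witten}\tag{1.1}
c_\rho\, e^{2\pi iK\CS(\rho)}\exp\Big(\sum_{n\ge1}Z_n(M,\rho)\,\hbar^n\Big).
\end{equation}
Here $c_\rho$ is the one-loop amplitude, made of Reidemeister torsion and spectral flow, and $Z_n(M,\rho)$ is the sum of the Feynman integrals of the connected trivalent graphs with $n+1$ loops. Axelrod and Singer proved that these integrals converge and define topological invariants (\cite{AS92,AS94}; see also \cite{Ko,BC,CS,KL}). The assertion that they are the higher coefficients in the expansion of $W_k(M)$ is the perturbative part of the asymptotic expansion conjecture (\cite{AS92}, \cite[\S7]{Oh}).

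Much is known about the expansion of $W_k(M)$ when $M$ is a Seifert manifold, by work of Freed--Gompf, Rozansky, Lawrence--Rozansky and Hikami (\cite{FG,Roz,LR,Hi}) and, more recently, of Andersen, Han, Li, Misteg\aa rd, Sauzin and Sun (\cite{AHL}). These results start from surgery formulas and do not evaluate Feynman integrals. Beasley and Witten explained their shape by a non-abelian localization of the path integral (\cite{BW}). Their argument, which is not a mathematical proof, predicts that the series in \eqref{eq:witten} stops after its first term. To our knowledge, the series $\sum_nZ_n(M,\rho)\hbar^n$ has not been computed for any acyclic $\rho$ on any manifold.

In this article we compute it for all Seifert manifolds with oriented base, all compact simple $G$ and all acyclic $\rho$. Let $e(M)$ be the Euler number and $(a_j,b_j)$ the invariants of the exceptional fibers, with the conventions of Section \ref{ss:pont}. We prove (Theorem \ref{thm:main})
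\begin{equation}\label{eq:intro}\tag{1.2}
Z_1(M,\rho)=-\frac{h^\vee\dim G}{24}\,\phi(M),\qquad Z_n(M,\rho)=0\quad(n\ge2),
\end{equation}
where
\begin{equation}\label{eq:phi}\tag{1.3}
\phi(M)=e(M)-3\sign e(M)-12\sum_j s(b_j,a_j)
\end{equation}
and $s(b,a)$ is the Dedekind sum.

The idea comes from the work of Kodani and Terashima on Hodge correlators (\cite{KT}). They put Goncharov's twistor propagator (\cite{Go}) on the edges of graphs with loops over a Riemann surface, and control the dependence on the twistor parameter by Stokes' theorem on compactified configuration spaces. In the middle of the twistor line their propagator is of Chern--Simons type, while at the ends loop terms disappear by a count of Hodge types. We use this mechanism, though none of the statements of \cite{KT}, in dimension three. A Seifert manifold has a holomorphic structure transverse to its fibers. We join an ordinary propagator to one which lies in the ideal generated by the transverse differentials $dz$. A trivalent graph has more edges than vertices, so its integrand is then zero.

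Two other sources should be credited. Gwilliam and Williams showed that Chern--Simons theory has a one-loop exact quantization in a holomorphic gauge (\cite{GW}). The point here is to compare such a gauge with the integrals of Axelrod and Singer, which is delicate because the holomorphic propagator has a logarithmic pole on the boundary of the configuration space. We control this pole by rotating each collapsing cluster. This device is due to Alekseev, Rossi, Torossian and Willwacher, who used it for configurations in the plane (\cite{ARTW}, see also \cite{RW}).

As consequences, we show that \eqref{eq:witten} holds to all orders for every non-trivial flat $SU(2)$-connection on every Brieskorn homology sphere (Corollary \ref{cor:brieskorn}), and that \eqref{eq:intro} remains true for complex flat connections underlying variations of Hodge structure (Theorem \ref{thm:complex}). We do not treat non-acyclic connections, such as the trivial one, or manifolds without a circle action. The general conjecture is therefore not settled here.

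The article is arranged as follows. Section \ref{s:2} recalls the invariants $Z_n(M,\rho)$. Section \ref{s:3} constructs the twistor propagator of a Seifert manifold. Section \ref{s:4} proves that the sum of the graph integrals takes the same value at its two ends. Section \ref{s:5} deduces \eqref{eq:intro}, and Section \ref{s:6} gives the consequences.

\subsection*{Notation}
The manifold $M$ is closed, connected and oriented. Differential forms are complex valued. We write $\fg$ for the complexified Lie algebra of $G$, with the invariant bilinear form for which long roots have square length $2$. The flat bundle with fiber $\fg$ defined by $\rho$ is denoted by $E$, and we always assume $H^\bullet(M;E)=0$. The Casimir tensor $\one\in E\otimes E$ extends to a flat section of $E\boxtimes E$ near the diagonal $\Delta\subset M\times M$, denoted by the same symbol. A form on $M\times M$ is \emph{odd} if it changes sign when the two factors, together with their coefficients, are exchanged. The symbol $\subset$ allows equality.

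\section{Review of perturbative Chern--Simons invariants}\label{s:2}
This section fixes the definition of $Z_n(M,\rho)$. We include the proof of its invariance, since the same steps will be applied later to singular propagators.

\subsection{Compactified configuration spaces}\label{ss:conf}
For a finite set $V$, let $C_V(M)$ be the Axelrod--Singer compactification of the space $\Conf_V(M)$ of injective maps $V\to M$ (\cite[\S5]{AS94}). It is a compact manifold with corners. It has one boundary face $\partial_S$ for each $S\subset V$ with $|S|\ge2$, along which the points of $S$ collide.

Let $\nu_S\to\Conf_{V/S}(M)$ be the bundle whose fiber consists of the injective maps $S\to T_xM$ modulo translations, where $x$ is the position of the collapsed point. The interior of $\partial_S$ is $\nu_S/\bR_+$, and $\nu_S$ is its bundle of inward normal vectors. By a \emph{slice} we mean a section of $\nu_S\to\nu_S/\bR_+$. For $e=(i,j)$ with $i\ne j$ in $S$, let $v_e:\nu_S\to TM\setminus0$ be the vector from $i$ to $j$. In particular, the boundary of $C_2(M)$ is the sphere bundle $STM$.

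Let $r$ be a symmetric function on $M\times M$, positive off $\Delta$, such that $r^2$ is smooth and has the same Hessian along $\Delta$ as the squared Riemannian distance. Put $r_S^2=\sum_{\{i,j\}\subset S}r(x_i,x_j)^2$. In the corner coordinates of \cite[\S5]{AS94}, $r_S$ is a positive smooth multiple of the product of the defining functions of the faces $\partial_{S'}$ with $S'\supset S$. By M\"obius inversion,
\begin{equation}\label{eq:lambda}
\lambda_S:=\prod_{S'\supset S}r_{S'}^{(-1)^{|S'|-|S|}}
\end{equation}
is a defining function of $\partial_S$, and $r_S=\prod_{S'\supset S}\lambda_{S'}$.

For a real vector bundle $T\to B$ of rank 3, we write $C_V(T)\to B$ for the compactified bundle of configurations in the fibers modulo translations and dilations. Thus $\partial_V=C_V(TM)$.

\subsection{Propagators and graph integrals}
Let $T$ be an oriented Euclidean bundle of rank 3 with a metric connection $\nabla$ of curvature $R$. Its angular form is
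\[
\eta_\nabla=\frac1{8\pi}\sum\epsilon_{abc}\,v^a\big(\nabla v^b\wedge\nabla v^c+R^{bc}\big),\qquad |v|=1 .
\]
It is closed, changes sign under $v\mapsto-v$, and has integral $1$ over each sphere. We regard it also as a form on $T\setminus0$. Suppose that $T=L\oplus\bR$ for a Hermitian line bundle $L$, and that $\nabla$ comes from a unitary connection on $L$. Writing $v=(w,t)$, we then have
\begin{equation}\label{eq:eta}
\eta_\nabla=\alpha_0\wedge dh-h\,d\alpha_0,\qquad \alpha_0=\frac1{2\pi}\operatorname{Im}\frac{\nabla w}{w},\qquad h=\frac{t}{2|v|}.
\end{equation}
The form $d\alpha_0$ comes from the base, and $(d\alpha_0)^2$ is the Pontryagin form $p_1(\nabla)$.

\begin{definition}
Let $\nabla$ be a metric connection on $TM$. A \emph{propagator} for $\nabla$ is a smooth closed odd form $P\in\Omega^2(C_2(M);E\boxtimes E)$ such that
\[
P|_{STM}=\eta_\nabla\one+\xi\qquad\text{for some }\xi\in\Omega^2(M;\wedge^2E).
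\]
\end{definition}

The Hodge propagator of a Riemannian metric is a propagator for its Levi-Civita connection (\cite{AS94}). The propagators of \cite{CS,KL} correspond to the trivial connection of a framing.

Let $\Gamma$ be a connected trivalent graph with vertex set $V$, where $|V|=2n$. It has $3n$ edges, and self-loops are allowed. Put $\xi(x_i)$ on a self-loop at $i$, put $P(x_i,x_j)$ on every other edge $(i,j)$, and contract at each vertex with the tensor $\langle[\cdot,\cdot],\cdot\rangle$. This gives a closed scalar form $\omega_\Gamma(P)$ of degree $6n$. Set
\begin{equation}
Z_n(P)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{C_V(M)}\omega_\Gamma(P).
\end{equation}
We use the usual orientation conventions for trivalent graphs (\cite{AS94,Le}). If $\eta\one$ is put on each edge and $0$ on each self-loop, the contraction gives $\mathsf w(\Gamma)\prod_e\eta_e$ for a number $\mathsf w(\Gamma)$. The overall sign is fixed by $\mathsf w(\Theta)=2h^\vee\dim G$ for the theta graph.

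\subsection{Change of propagator}
The integral of $\prod_ev_e^*\eta_\nabla$ along the fibers of $C_V(T)\to B$ is a 4-form, given by an invariant quadratic polynomial in the curvature. So there are constants $\beta_n$, depending only on $G$, with
\begin{equation}\label{eq:beta}
\sum_\Gamma\frac{\mathsf w(\Gamma)}{|\Aut\Gamma|}\int_{C_V(T)/B}\prod_ev_e^*\eta_\nabla=\beta_n\,p_1(\nabla).
\end{equation}
For $n=1$, formula \eqref{eq:eta} gives $\int\eta_\nabla^3=\big(\int_{-1/2}^{1/2}3h^2dh\big)p_1(\nabla)=\frac14p_1(\nabla)$. Since $|\Aut\Theta|=12$,
\begin{equation}\label{eq:beta1}
\beta_1=\frac{h^\vee\dim G}{24}.
\end{equation}

For a metric connection $\nabla$ on $TM$, choose a compact oriented 4-manifold $W$ with boundary $M$ and a connection $\widetilde\nabla$ on $TW$ equal to $d\oplus\nabla$ on a collar. By the signature theorem, the number
\[
\mathsf p(\nabla)=\int_Wp_1(\widetilde\nabla)-3\sign(W)
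\]
depends only on $\nabla$.

\begin{proposition}[cf.\ \cite{AS94,BC,CS,KL}]\label{prop:inv}
Let $P$ be a propagator for $\nabla$. The number
\[
Z_n(M,\rho):=Z_n(P)-\beta_n\,\mathsf p(\nabla)
\]
is independent of $P$, of $\nabla$ and of the metric.
\end{proposition}

This is the invariant in Atiyah's canonical 2-framing (\cite{At}), the one that appears in \eqref{eq:witten}.

\begin{proof}
Let $P_0,P_1$ be propagators for $\nabla_0,\nabla_1$. Join the metrics and connections by a path, and let $\beeta$ be the resulting angular form on $[0,1]\times STM$.

Consider the $E\boxtimes E$-valued forms on $C_2(M)$ whose restriction to the boundary comes from $M$. By excision and the five lemma, this complex has cohomology $H^\bullet(M\times M;E\boxtimes E)=0$. The corresponding complex on $[0,1]\times C_2(M)$, relative to the two ends, is then acyclic too. Take any odd form on $[0,1]\times C_2(M)$ with ends $P_0,P_1$ and with boundary value $\beeta\one$ plus a form on $[0,1]\times M$. Its differential is a cocycle in this complex. Subtracting an odd primitive, we obtain a closed form $\bP$ with ends $P_0,P_1$ and boundary value $\beeta\one+\boldsymbol\xi$.

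By Stokes' theorem, $Z_n(P_1)-Z_n(P_0)$ is a sum of integrals of the $\omega_\Gamma(\bP)$ over the faces $[0,1]\times\partial_S$. On such a face, an edge joining two distinct vertices of $S$ carries $\beeta\one+\boldsymbol\xi$. Expand the product, and let $A$ be the set of edges on which $\beeta\one$ is chosen. The corresponding term has the form
\begin{equation}\label{eq:term}
\prod_{e\in A}v_e^*\beeta\ \wedge\ \big(\text{a closed form on }[0,1]\times\Conf_{V/S}(M)\big),
\end{equation}
and is integrated over a slice. There are three cases.

\smallskip\noindent
(a) \emph{$|S|\ge3$, and some vertex $x\in S$ meets at most two edges of $A$.} Use the slice on which the configuration $S\setminus\{x\}$ has size $1$, so that $x$ moves freely in the tangent space. If $x$ meets at most one edge of $A$, the form has degree at most two in $x$, and its top-degree part vanishes. Suppose that $x$ meets two edges, with other ends $y,y'$, possibly equal. Kontsevich's involution $x\mapsto y+y'-x$ (\cite{Ko}) is defined almost everywhere on the slice. It reverses the orientation and preserves $\beeta(x-y)\wedge\beeta(y'-x)$. So the integral vanishes.

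\smallskip\noindent
(b) \emph{$|S|=2$ and $|A|\le2$.} Use the unit sphere as slice. The fiber integral of $\beeta^{|A|}$ is zero for $|A|=0$, and also for $|A|=2$ by the antipodal map. For $A=\{e\}$ it is $1$. What remains is the integral of the graph $\Gamma/e$, whose self-loops carry $\boldsymbol\xi$. In the sum over $\Gamma$, the three ways of opening the four-valent vertex of $\Gamma/e$ cancel by the Jacobi identity. This is the usual IHX argument, and it is the reason for allowing self-loops (\cite{CS,KL}).

\smallskip\noindent
(c) \emph{Every vertex of $S$ meets three edges of $A$.} Since $\Gamma$ is connected, $S=V$ and $A$ contains all edges. By \eqref{eq:beta}, these terms add up to $\beta_n$ times the integral of the Pontryagin form over $[0,1]\times M$. This is $\beta_n(\mathsf p(\nabla_1)-\mathsf p(\nabla_0))$.
\end{proof}

\section{The twistor propagator of a Seifert manifold}\label{s:3}
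From now on $M$ carries an effective circle action without fixed points. Equivalently, it is a Seifert manifold whose base $X=M/S^1$ is an oriented orbifold. This section constructs a family of closed forms joining a propagator to a form of holomorphic type.

\subsection{The transverse Hodge filtration}
Choose a complex structure and a Hermitian metric on $X$, and a connection form $\kappa$ on $M$, that is, an invariant real 1-form with value $1$ on the generator of the action. A holomorphic coordinate $z$ of an orbifold chart is a local function on $M$, constant along the orbits. In it the metric of $X$ reads $e^{2\varphi(z)}|dz|^2$.

Give $M$ the metric $\kappa^2+e^{2\varphi}|dz|^2$. Then $TM=L\oplus\bR$, where $L=\ker\kappa$ is the pullback of $TX$. Let $\nabla^{\Sei}$ be the sum of the Levi-Civita connection of $X$ on $L$ and the trivial connection on $\bR$.

Let $F^p\Omega(M^m)$ be the ideal generated locally by the $p$-fold products of $dz_1,\dots,dz_m$, and use the same notation for forms with values in flat bundles. It is a subcomplex, and
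\begin{equation}\label{eq:F}
F^p\wedge F^q\subset F^{p+q},\qquad F^{m+1}\Omega(M^m)=0 .
\end{equation}

\begin{lemma}\label{lem:acyclic}
The complex $F^1\Omega(M\times M;E\boxtimes E)$ is acyclic.
\end{lemma}

\begin{proof}
The class of a regular fiber is central in $\pi_1(M)$, so its holonomy lies in the centralizer of the image of $\rho$. This centralizer is finite because $H^0(M;E)=0$. Hence parallel transport along the orbits defines an action on $E$ of a finite cover of the circle. Let $E_0$ be the unitary flat orbifold bundle on $X$ formed by the vectors fixed by the holonomy of the fiber.

By Cartan's formula, averaging is chain homotopic to the identity. The invariant $E$-valued forms are the $\gamma+\kappa\wedge\gamma'$ with $\gamma,\gamma'\in\Omega(X;E_0)$. The resulting Gysin sequence and the vanishing of $H^\bullet(M;E)$ give $H^j(X;E_0)\cong H^{j+2}(X;E_0)$ for all $j\in\mathbb Z$. Thus $H^\bullet(X;E_0)=0$. By the K\"unneth formula and Hodge theory with unitary coefficients on the K\"ahler orbifold $X\times X$, all Dolbeault groups of $E_0\boxtimes E_0$ vanish. So $F^1\Omega(X\times X;E_0\boxtimes E_0)$ is acyclic.

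On $M\times M$, the two circle actions and the contractions with their generators preserve $F^1$. We may therefore replace the complex in the statement by its invariant part. Filter this part by the degree in the two copies of $\kappa$. The graded pieces are sums of shifted copies of $F^1\Omega(X\times X;E_0\boxtimes E_0)$, and the lemma follows.
\end{proof}

\subsection{Singular forms near the diagonal}
On a small symmetric tubular neighbourhood $U$ of $\Delta$, choose a symmetric function $Q\ge0$ which in each chart has the form
\[
Q(x,y)=e^{2\psi(z(x),z(y))}|w|^2,\qquad w=z(y)-z(x),
\]
with $\psi$ smooth and $\psi(z,z)=\varphi(z)$. To obtain one, patch the local expressions $\log|w|^2+\varphi(z(x))+\varphi(z(y))$ for $\log Q$ by a partition of unity on $X$ and symmetrize. Let $t(x,y)$ be the integral of $\kappa$ along the short geodesic from $x$ to $y$, and put
\[
r=\sqrt{t^2+Q},\qquad h=\frac t{2r}.
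\]
Shrinking $U$, we extend $r$ to a function on $M\times M$ as in Section \ref{ss:conf}. The operators $\partial$ and $\bar\partial$ act on functions of the transverse coordinates. On the dense set $Q>0$, define
\begin{equation}
\alpha_0=\frac1{4\pi i}(\partial-\bar\partial)\log Q,\qquad \alpha_1=\frac1{2\pi i}\partial\log Q,\qquad \Phi_j=-d(h\alpha_j)\quad(j=0,1).
\end{equation}

\begin{lemma}\label{lem:local}
\begin{enumerate}[(1)]
\item $\Phi_0$ extends to a smooth closed odd form on the blow-up of $U$ along $\Delta$. Its boundary value is $\eta_{\nabla^{\Sei}}$.
\item $\Phi_1=\Phi_0+\frac1{2\pi i}\,d\log r\wedge dh$. It is a smooth closed odd form on $U\setminus\Delta$ and belongs to $F^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The exchange of the two points fixes $Q$ and $r$ and changes the sign of $h$, so both forms are odd.

(1) In a chart, $\alpha_0=\frac1{2\pi}d\arg w+a$, where $a=\frac1{2\pi i}(\partial-\bar\partial)\psi$ is smooth. Hence
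\[
\Phi_0=\frac1{2\pi}d\arg w\wedge dh+a\wedge dh-h\,da .
\]
The functions $(e^\psi w,t)$ are normal coordinates along $\Delta$, so $(e^\psi w,t)/r$ is a smooth map from the blow-up to $S^2$. The first term is the pullback of the normalized area form, and $h$ is smooth on the blow-up. Along $\Delta$, the form $a$ restricts to $\frac1{2\pi i}(\partial-\bar\partial)\varphi$. Since the connection on $L$ is $\nabla w=dw+2w\,\partial\varphi$, the boundary value is \eqref{eq:eta}.

(2) We have $\alpha_1=\alpha_0+\frac1{4\pi i}d\log Q$ and $Q=r^2(1-4h^2)$. Therefore $d\log Q\wedge dh=2\,d\log r\wedge dh$, which gives the formula and the smoothness off $\Delta$. Where $Q>0$, the form $h\alpha_1$ lies in $F^1$, and hence so does $\Phi_1$. By continuity this holds on $U\setminus\Delta$.
\end{proof}

\subsection{The global propagators}\label{ss:global}
Let $\chi$ be a symmetric cutoff function supported in $U$ and equal to $1$ near $\Delta$. The form $d\chi\wedge\Phi_1\one$ is smooth on $M\times M$, closed, odd, and lies in $F^1$. By Lemma \ref{lem:acyclic} it equals $d\zeta$ for a smooth odd form $\zeta\in F^1\Omega^2(M\times M;E\boxtimes E)$. Put
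\begin{equation}
P^{\hol}=\chi\Phi_1\one-\zeta,\qquad \xi=-\zeta|_\Delta .
\end{equation}
Both forms are closed and lie in $F^1$.

\begin{definition}
The \emph{twistor propagator} is the closed odd form
\[
\bP=P^{\hol}+\frac1{2\pi i}\,d\big((u-1)\,\chi\log r\,dh\big)\one
\]
on $[0,1]\times\Conf_2(M)$, where $u$ is the coordinate of $[0,1]$. On self-loops we put $\xi$, for all $u$.
\end{definition}

By Lemma \ref{lem:local},
\begin{equation}\label{eq:dec}
\bP=\chi\bPhi\one+\bzeta,\qquad 
\bPhi=\Big(\Phi_0+\frac u{2\pi i}\,d\log r\wedge dh\Big)+\frac{\log r}{2\pi i}\,du\wedge dh,
\end{equation}
where $\bzeta=\frac{u-1}{2\pi i}\log r\,d\chi\wedge dh\,\one-\zeta$ is smooth on $[0,1]\times C_2(M)$ and has boundary value $\xi$. Thus $P:=\bP|_{u=0}$ is a propagator for $\nabla^{\Sei}$, while $\bP|_{u=1}=P^{\hol}$.

The model of $\bPhi$ on the normal bundle is the form on $[0,1]\times(TM\setminus0)$ given, in the notation of \eqref{eq:eta}, by
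\begin{equation}\label{eq:model}
\beeta=\Big(\alpha_0+\frac1{2\pi i}\,d(u\log|v|)\Big)\wedge dh-h\,d\alpha_0 .
\end{equation}
It is closed, changes sign under $v\mapsto-v$, and is invariant under the rotations of $L$. It restricts to $\eta_{\nabla^{\Sei}}$ on the unit sphere bundle.

\begin{remark}
With $u'=(1+u)/2$, one has
\[
\alpha_0+\frac1{4\pi i}\,d(u\log Q)=\frac1{2\pi i}\big(u'\partial-(1-u')\bar\partial+du'\big)\log Q .
\]
The operator on the right is the one used along the twistor line in \cite{Go,KT}. Our interval runs from the real point $u'=\frac12$ to the holomorphic point $u'=1$.
\end{remark}

\section{Stokes formula along the twistor line}\label{s:4}
The forms $\omega_\Gamma(\bP)$ are not smooth on $N=[0,1]\times C_V(M)$, which has dimension $6n+1$. This section shows that their boundary terms can nevertheless be treated as in Proposition \ref{prop:inv}.

\subsection{Admissible logarithmic forms}
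A \emph{logarithmic form} on $N$ is an element of the algebra generated by the smooth forms and the $d\lambda_S/\lambda_S$. It has a \emph{leading part} $\omega^S$ along $\partial_S$, which is a dilation invariant form on $[0,1]\times\nu_S$. To obtain it, identify a collar of the open face with a part of $\nu_S$, pull $\omega$ back by the dilation of ratio $\epsilon$, and let $\epsilon\to0$. Equivalently, $\omega^S$ is the value along the face of $\omega$ as a section of the exterior algebra of the logarithmic cotangent bundle.

Let $\mathsf e$ be the generator of the dilations of $\nu_S$. Let $\mathsf j$ be the generator of the circle action on $\nu_S$ which rotates the summand $L_x$ of $T_xM$, with period $2\pi$.

\begin{definition}
A logarithmic form $\omega$ is \emph{admissible along} $\partial_S$ if $\omega^S$ is annihilated by contraction with the complex vector field $Y=\mathsf e+iu\,\mathsf j$.
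\end{definition}

Products of admissible forms are admissible. For forms with values in flat bundles, the definition is applied to the components in flat frames.

\begin{lemma}\label{lem:adm}
\begin{enumerate}[(1)]
\item A logarithmic form of top degree which is admissible along $\partial_S$ has no pole along $\partial_S$.
\item For $S'\ne S$, the form $d\lambda_{S'}/\lambda_{S'}$ is admissible along $\partial_S$. The function on $\nu_S$ induced by $\lambda_S$ is rotation invariant.
\item Pull back one of the three forms
\[
\chi\Big(\Phi_0+\frac u{2\pi i}\,d\log r\wedge dh\Big)\one,\qquad \chi\,du\wedge dh\,\one,\qquad \bzeta
\]
along an edge, or $\xi$ along a self-loop. The result is a logarithmic form, admissible along every face.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $Y$ vanishes nowhere, so a top-degree form annihilated by it is zero. The coefficient of a logarithmic volume form therefore vanishes on the interior of $\partial_S$. By continuity it vanishes on all of $\partial_S$, and it is divisible by $\lambda_S$.

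(2) If $S''\subset S$, then $r_{S''}$ induces on $\nu_S$ the Euclidean size of $S''$, which is rotation invariant and homogeneous of degree one. Otherwise it restricts to a positive function pulled back from $\Conf_{V/S}(M)$. By \eqref{eq:lambda}, the leading part of $d\log\lambda_{S'}$ takes the value $0$ on $\mathsf j$, and on $\mathsf e$ it takes the value
\[
\sum_{S'\subset S''\subset S}(-1)^{|S''|-|S'|}=\delta_{SS'}.
\]

(3) The forms are logarithmic because $\log r(x_i,x_j)=\sum_{S'\ni i,j}\log\lambda_{S'}$. Unless the edge joins two distinct vertices of $S$, the leading part is pulled back from $[0,1]\times\Conf_{V/S}(M)$, and there is nothing to prove. If it does join two such vertices, the three leading parts are the pullbacks by $v_e$ of
\[
\Big(\Big(\alpha_0+\frac u{2\pi i}\,d\log|v|\Big)\wedge dh-h\,d\alpha_0\Big)\one,\qquad du\wedge dh\,\one,\qquad\xi .
\]
The forms $dh$, $du$, $d\alpha_0$ and $\xi$ are annihilated by $\mathsf e$ and $\mathsf j$. Finally,
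\[
\iota_Y\Big(\alpha_0+\frac u{2\pi i}\,d\log|v|\Big)=\frac{iu}{2\pi}+\frac u{2\pi i}=0.\qedhere
\]
\end{proof}

\subsection{Boundary terms}
For small $\epsilon>0$, let $N^\epsilon\subset N$ be defined by $\lambda_{S}\ge\epsilon$ for all $S$. It is a compact manifold with corners on which $\omega_\Gamma(\bP)$ is smooth. Let $\partial_SN^\epsilon$ be its face $\lambda_S=\epsilon$.

Fix $\Gamma$ and $S$. Expand $\omega_\Gamma(\bP)$ by choosing one of the two summands $\chi\bPhi\one$ and $\bzeta$ on each edge that joins two distinct vertices of $S$. Let $\omega$ be one term, and $A$ the set of edges on which the first summand is chosen. By Lemma \ref{lem:adm} (3), and because $du\wedge du=0$,
\begin{equation}\label{eq:logs}
\omega=\omega_0+\sum_e(\log r_e)\,\omega_e ,
\end{equation}
where $r_e=r(x_i,x_j)$ for $e=(i,j)$, and $\omega_0,\omega_e$ are logarithmic forms admissible along all faces. Define $\omega^S$ by taking their leading parts and replacing $\log r_e$ by $\log|v_e|$ for the edges inside $S$. Then $\omega^S$ is a form of the shape \eqref{eq:term}, with $\beeta$ given by \eqref{eq:model}. It is closed, rotation invariant, and satisfies $\iota_Y\omega^S=0$.

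\begin{lemma}\label{lem:boundary}
\begin{enumerate}[(1)]
\item The form $\omega^S$ is absolutely integrable over the slice $\lambda_S=\epsilon$ of $[0,1]\times\nu_S$, and
\[
\int_{\partial_SN^\epsilon}\omega=\int_{\{\lambda_S=\epsilon\}}\omega^S+o(1)\qquad(\epsilon\to0).
\]
\item The pullback of $\omega^S$ to $[0,1]\times(\nu_S/\bR_+)$ is the same for all rotation invariant slices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\omega_\bullet$ be one of the forms in \eqref{eq:logs}. By Lemma \ref{lem:adm} (2), the top-degree form $\frac{d\lambda_S}{\lambda_S}\wedge\omega_\bullet$ is admissible along all faces other than $\partial_S$. By Lemma \ref{lem:adm} (1), it has no pole along them. So near $\partial_S$ it equals $\frac{d\lambda_S}{\lambda_S}\wedge\gamma_\bullet$ for a form $\gamma_\bullet$ which is smooth up to all corners. The forms $\omega_\bullet$ and $\gamma_\bullet$ agree on the level sets of $\lambda_S$.

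Work in local coordinates that include the relevant functions $\lambda_{S'}$. Each $\log r_e$ is a sum of functions $\log\lambda_{S'}$, so it is integrable on these level sets. Replace $\gamma_\bullet$ by its value at $\lambda_S=0$, and drop the conditions $\lambda_{S'}\ge\epsilon$ for $S'\neq S$. Each operation changes the integral by $O(\epsilon|\log\epsilon|)$. The result is the absolutely convergent integral of $\omega^S$ over the slice.

(2) Two rotation invariant slices have the form $\sigma$ and $e^f\sigma$, with $f$ a rotation invariant function. Put $\sigma_c=e^{cf}\sigma$. Since $\omega^S$ is closed and $\iota_{\mathsf e}\omega^S=-iu\,\iota_{\mathsf j}\omega^S$, the homotopy formula gives
\[
\frac d{dc}\,\sigma_c^*\omega^S=d\big(f\,\sigma_c^*\iota_{\mathsf e}\omega^S\big)=-i\,d\,\iota_{\mathsf j}\big(uf\,\sigma_c^*\omega^S\big).
\]
The form $uf\,\sigma_c^*\omega^S$ has top degree $6n$. So the right-hand side is $-i$ times its Lie derivative along $\mathsf j$, which vanishes by rotation invariance.
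\end{proof}

\subsection{Comparison of the two ends}

\begin{theorem}\label{thm:stokes}
For every $n\ge1$, the integrals below converge absolutely, and
\[
Z_n(P)=\sum_\Gamma\frac1{|\Aut\Gamma|}\int_{\Conf_V(M)}\omega_\Gamma(P^{\hol}).
\]
\end{theorem}

\begin{proof}
For fixed $u$, the form $\omega_\Gamma(\bP)$ is an admissible logarithmic form of top degree on $C_V(M)$. It is smooth by the argument of Lemma \ref{lem:adm} (1), which gives the convergence.

Apply Stokes' theorem to the closed form $\omega_\Gamma(\bP)$ on $N^\epsilon$, sum over $\Gamma$, and let $\epsilon\to0$. By Lemma \ref{lem:boundary}, the difference of the two sides of the asserted equality is a sum of absolutely convergent integrals of the terms \eqref{eq:term}. Each of them may be computed on any rotation invariant slice.

The slices used in cases (a) and (b) of the proof of Proposition \ref{prop:inv} are rotation invariant. Apart from absolute convergence, those cases used only the following facts: each edge of $A$ carries the same 2-form $\beeta$, pulled back by its edge vector; $\beeta$ changes sign under $v\mapsto-v$; and $\beeta$ has integral $1$ over the unit sphere. All of these hold for \eqref{eq:model}. So the terms of type (a) vanish, and those of type (b) vanish or cancel.

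It remains to consider type (c), the form $\prod_ev_e^*\beeta$ on the slice of $[0,1]\times\nu_V$ where the configuration has size $1$. Fix $x\in M$, and choose a unitary frame of $L$ whose connection form vanishes at $x$. In this frame, at the points over $x$, the only differentials from $[0,1]\times M$ that occur in \eqref{eq:model} are $du$ and the 2-form $d\alpha_0$. A top-degree form must have degree $4$ in $[0,1]\times M$. But $du\wedge d\alpha_0$ has degree $3$, and $(d\alpha_0)^2=0$ on $M$. So these terms vanish identically.
\end{proof}

\section{Evaluation of the invariants}\label{s:5}
Theorem \ref{thm:stokes} will give $Z_n(P)=0$. To pass to $Z_n(M,\rho)$, we also need the two factors of the correction $\beta_n\,\mathsf p(\nabla^{\Sei})$.

\subsection{The framing constants}
The next statement should be compared with the computation by Khoroshkin and Willwacher of the $SO(3)$-equivariant graph integrals up to gauge equivalence (\cite{KW}). We give a direct proof, so that our argument does not depend on that work.

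\begin{lemma}\label{lem:beta}
One has $\beta_n=0$ for $n\ge2$.
\end{lemma}

\begin{proof}
Take $B=\mathbb{CP}^2$ and $T=L\oplus\bR$, where $L=\mathcal O(1)$ has a unitary connection. Then $\int_Bp_1=1$. Identify the interior of $C_V(T)$ with the configurations of size $r_V=1$. Put the form \eqref{eq:model} on every edge, and $0$ on self-loops.

Section \ref{section4ref} applies without change to $[0,1]\times C_V(T)$. Its faces $\partial_S$ are indexed by the proper subsets $S$, their defining functions are given by \eqref{eq:lambda}, and the leading parts are the same as before. Case (c) does not occur. Hence the integral over $B$ of the left-hand side of \eqref{eq:beta}, which is $\beta_n$, can be computed at $u=1$. There an edge $e$ carries
\[
\frac1{2\pi i}\frac{\nabla w_e}{w_e}\wedge dh_e-h_e\,d\alpha_0 ,
\]
where $w_e$ is the $L$-component of $v_e$. The $w_e$ are differences of $2n$ vectors, so the 1-forms $\nabla w_e$ span a space of dimension at most $2n-1$. Moreover $(d\alpha_0)^3=0$ on $B$. A non-zero product of $3n$ such factors therefore requires $3n\le(2n-1)+2$, that is, $n=1$.
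\end{proof}

\subsection{The Pontryagin number of the Seifert connection}\label{ss:pont}
Let $D\to X$ be the orbifold disc bundle with oriented boundary $M$. We define $e(M)\in\mathbb Q$ as the self-intersection number of its zero section. The singular points of $D$ correspond to the exceptional fibers. They are cones $\bC^2/\mu_{a_j}$, where $\mu_{a_j}$ acts with weights $(1,b_j)$. These are the invariants used in \eqref{eq:phi}.

\begin{lemma}\label{lem:phi}
One has $\mathsf p(\nabla^{\Sei})=\phi(M)$.
\end{lemma}

\begin{proof}
The tangent bundle of $D$ is the sum of the pullback of $TX$ and the vertical line bundle. Near $M$, trivialize the latter by the radial vector, and extend the trivial connection over $D$. Together with the connection of $TX$, this extends $d\oplus\nabla^{\Sei}$. The Pontryagin form is the sum of the squares of the two Chern forms. The square for $TX$ vanishes, and the other Chern form represents the Thom class. Thus $\int_Dp_1=e(M)$, and also $\sign(D)=\sign e(M)$.

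Change the connection in the interior of $D$ so that, near each cone point, it is the Levi-Civita connection of a cylinder over the round lens space $S^3/\mu_{a_j}$. The cylinder is conformally flat, so its Pontryagin form vanishes, and the integral is unchanged. Removing the cones and using the additivity of the signature gives
\[
\mathsf p(\nabla^{\Sei})=e(M)-3\sign e(M)+\sum_j\mathsf p_j ,
\]
where $\mathsf p_j$ is the value of $\mathsf p$ on the Levi-Civita connection of the $j$-th lens space. By the Atiyah--Patodi--Singer theorem, $\mathsf p_j$ is three times the signature eta invariant. The latter equals
\[
-\frac1{a_j}\sum_{m=1}^{a_j-1}\cot\frac{\pi m}{a_j}\cot\frac{\pi mb_j}{a_j}=-4s(b_j,a_j)
\]
by \cite[II, Proposition 2.12]{APS}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $M$ be a closed oriented Seifert manifold with oriented base, $G$ a compact simple Lie group, and $\rho$ an acyclic flat $G$-connection on $M$. Then
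\[
Z_1(M,\rho)=-\frac{h^\vee\dim G}{24}\,\phi(M),\qquad Z_n(M,\rho)=0\quad(n\ge2).
\]
\end{theorem}

\begin{proof}
Each of the $3n$ edges of $\Gamma$ contributes to $\omega_\Gamma(P^{\hol})$ a factor in $F^1$, namely $P^{\hol}$ or $\xi$. So this form lies in $F^{3n}$ on an open subset of $M^{2n}$, and it is zero by \eqref{eq:F}. Theorem \ref{thm:stokes} gives $Z_n(P)=0$ for all $n\ge1$. Since $P$ is a propagator for $\nabla^{\Sei}$, Proposition \ref{prop:inv} gives
\[
Z_n(M,\rho)=-\beta_n\,\mathsf p(\nabla^{\Sei}).
\]
Now apply \eqref{eq:beta1} and Lemmas \ref{lem:beta} and \ref{lem:phi}.
\end{proof}

\begin{remark}
By Proposition \ref{prop:inv}, the theorem evaluates the sum of Feynman integrals for every propagator. In particular, for the Hodge propagator of any metric on $M$, the sum vanishes in each loop order at least three.
\end{remark}

\section{Some consequences}\label{s:6}
We first compare Theorem \ref{thm:main} with the quantum invariants, and then extend it to complex connections.

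\subsection{The asymptotic expansion for Brieskorn spheres}
Let $M=\Sigma(a_1,a_2,a_3)$, with $a_1,a_2,a_3\ge2$ pairwise coprime, oriented as the link of a singularity. Put $a=a_1a_2a_3$. Then $e(M)=-1/a$ and $b_j\,a/a_j\equiv-1\pmod{a_j}$, so that
\begin{equation}\label{eq:phiB}
\phi(M)=3-\frac1a+12\sum_{j=1}^3s(a/a_j,a_j).
\end{equation}
Take $G=SU(2)$. There are finitely many non-trivial flat connections, and all are irreducible and acyclic (\cite{FS}).

We use the following result of Lawrence--Rozansky and Hikami (\cite{LR,Hi}, see also \cite{Roz}). Normalize $W_k$ by $W_k(S^3)=\sqrt{2/K}\sin(\pi/K)$, where $K=k+2$. Then, to all orders as $k\to\infty$,
\begin{equation}\label{eq:LR}
W_k(M)\sim W_k(S^3)\,\tau_M(\hbar)+e^{-\phi(M)\hbar/4}\sum_{\rho\ \text{non-trivial}}c_\rho\,e^{2\pi iK\CS(\rho)} .
\end{equation}
Here $\tau_M$ is the Ohtsuki series, $\phi(M)$ is the number \eqref{eq:phiB}, and the constants $c_\rho$, which do not depend on $k$, are Witten's one-loop amplitudes.

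\begin{corollary}\label{cor:brieskorn}
For every Brieskorn homology sphere $M$ and $G=SU(2)$,
\[
W_k(M)\sim W_k(S^3)\,\tau_M(\hbar)+\sum_{\rho\ \text{non-trivial}}c_\rho\,e^{2\pi iK\CS(\rho)}\exp\Big(\sum_{n\ge1}Z_n(M,\rho)\hbar^n\Big).
\]
Thus the prediction \eqref{eq:witten} holds to all orders at every non-trivial flat connection.
\end{corollary}

\begin{proof}
For $SU(2)$ one has $h^\vee\dim G=6$. By Theorem \ref{thm:main}, the last exponential equals $e^{-\phi(M)\hbar/4}$. Compare with \eqref{eq:LR}.
\end{proof}

\begin{example}
For the Poincar\'e sphere $\Sigma(2,3,5)$ we find $\phi=3-\frac1{30}+\frac23+\frac{12}5=\frac{181}{30}$. Both non-trivial flat $SU(2)$-connections have $Z_1=-\frac{181}{120}$ and $Z_n=0$ for $n\ge2$.
\end{example}

\begin{remark}
The sign of $\hbar$ has not been adjusted to fit \eqref{eq:LR}. With our normalization of $\mathsf w(\Theta)$, the two-loop term of the trivial connection on a homology sphere is $6\lambda(M)\hbar$, where $\lambda$ is the Casson invariant (see \cite{Le}). This is also the linear term of $\tau_M$ (\cite{Mu}).
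\end{remark}

\subsection{Complex flat connections}
The definition of $Z_n(M,\rho)$ makes sense for complex $G$. Compactness was used only in Lemma \ref{lem:acyclic}, and Hodge theory can take its place.

\begin{theorem}\label{thm:complex}
Let $G$ be a complex simple group and $\rho$ an acyclic flat $G$-connection on $M$. Suppose that $E$ is the pullback of a polarizable complex variation of Hodge structure on $X$ for which the Lie bracket has type $(0,0)$. Then the formulas of Theorem \ref{thm:main} hold, with $\dim G$ the complex dimension.
\end{theorem}

\begin{proof}
On forms with values in tensor products of $E$, let $F^\bullet$ now be the tensor product of the previous filtration with the Hodge filtration of the coefficients. It consists of subcomplexes by Griffiths transversality. By Deligne's K\"ahler identities (\cite[\S2]{Zu}), its spectral sequence on $X\times X$ degenerates at the first page. So its graded pieces are acyclic, and the proof of Lemma \ref{lem:acyclic} applies. The vertex tensor has type $(0,0)$, so a graph whose edges lie in $F^1$ still gives a scalar form in $F^{3n}=0$.

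The only new point is that $\one$ need not lie in $F^0$ away from $\Delta$. In a chart, take a holomorphic frame $(\varepsilon_m)$ of $E$ adapted to the Hodge filtration, with dual frame $(\varepsilon^m)$. The section $\sum_m\varepsilon_m(x)\otimes\varepsilon^m(y)$ lies in $F^0$, is holomorphic, and equals $\one$ where $w=0$. Patching and symmetrizing, we obtain a smooth symmetric section $\one'$ of $F^0$ on $U$ such that $\one'-\one$ is locally $w$ times a smooth section.

The 1-form $\mu=\alpha_1(\one'-\one)$ is then smooth on $U$, and its pullback to $\Delta$ is zero. The form
\[
-d(h\alpha_1\one')=\Phi_1\one-d(h\mu)
\]
is closed, odd, and lies in $F^1$. Use it instead of $\Phi_1\one$ in Section \ref{ss:global}. This adds to $\bzeta$ the form $-\chi\,d(h\mu)$, which is smooth on $C_2(M)$ with boundary value zero. The decomposition \eqref{eq:dec} keeps all its stated properties, and the rest of the proof is unchanged.
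\end{proof}

\begin{remark}
An acyclic local system is rigid. Simpson proved that rigid semisimple local systems underlie variations of Hodge structure (\cite[Lemma 4.5]{Si92}, and \cite{Si11} for orbifolds). So Theorem \ref{thm:complex} applies to every irreducible acyclic flat $SL_N(\bC)$-connection on $M$.
\end{remark}

\makeatletter
\def\@currentlabel{4}\label{section4ref}
\makeatother

\end{document}
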